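\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath,enumitem,geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}

\setlist[enumerate]{label={\rm(\roman*)}}
\newcommand{\defi}[1]{\emph{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cp}{\mathcal P}
\newcommand{\co}{\mathcal O}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\gp}[2]{\langle #1,#2\rangle}

\title{Rough transitivity, edge-sliding, and homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a graph of bounded degree that is roughly transitive ---i.e.\ any vertex can be sent to any other by a quasi-isometry with fixed constants--- but is not quasi-isometric to any metric space with a transitive isometry group. This answers a question of Benjamini. Our quasi-isometries have additive distortion only, and the graph can be chosen to be amenable, or to be Gromov-hyperbolic. There is an analogous family of finite graphs.

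The examples are variants of Baumslag--Solitar graphs in which the multiplier switches between $2$ and $3$ according to a Sturmian sequence. In the amenable case, their symmetries can be described using the edge-sliding operation of Georgakopoulos \& Molinari. The obstruction to homogeneity is arithmetic.

We also obtain continuum many quasi-isometry classes of such graphs, and a metabelian approximate group that is not coarsely equivalent to any group.
\end{abstract}

\section{Introduction}

Many theorems on the large-scale geometry of graphs assume some symmetry, and it is a basic problem to decide which notions of symmetry remain distinct up to quasi-isometry. The best known instance is the question of Woess whether every connected, locally finite, vertex-transitive graph is quasi-isometric to a Cayley graph. Diestel \& Leader \cite{DL} proposed counterexamples, which were confirmed by Eskin, Fisher \& Whyte \cite{EFW}.

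We are concerned with the next notion in this hierarchy. Call a graph \defi{$(M,A)$-transitive} if for any two vertices $p,q$ it has an $(M,A)$-quasi-isometry to itself that maps $p$ to $q$. Call it \defi{roughly transitive} if this holds for some $M,A$. The notion is due to Elek \& Tardos \cite{ET}, who studied harmonic Dirichlet functions on amenable roughly transitive graphs. Benjamini, Finucane \& Tessera \cite{BFT} considered it for families of finite graphs. A metric space is \defi{homogeneous} if its isometry group is transitive. Every graph quasi-isometric to a homogeneous space is roughly transitive, which accounts for vertex-transitive graphs as well as for nets in Lie groups. Benjamini asked whether there are any other examples.

\begin{question}[Benjamini \cite{Ben}] \label{Q Ben}
Is there an infinite roughly transitive graph that is not quasi-isometric to any homogeneous metric space?
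\end{question}

We are not aware of any previous example. We show that there is one even with $M=1$.

\begin{theorem} \label{main}
There is a connected, $8$-regular, amenable graph $\Gamma$ such that
\begin{enumerate}
\item for any two vertices $p,q$, some permutation of $V(\Gamma)$ maps $p$ to $q$ and changes no distance by more than $14$, and
\item $\Gamma$ is not quasi-isometric to any homogeneous metric space.
\end{enumerate}
\end{theorem}

The homogeneous spaces ruled out here need not be proper or geodesic.

\medskip
The construction can be described using the \defi{edge-sliding} of Georgakopoulos \& Molinari \cite{GM}, recalled in Section~\ref{sec ES}. Their idea is that arbitrarily many edges can be moved at once, at bounded cost to the metric, provided they move along a frame of edges that stay put. They use this to describe quasi-isometries in terms of intersection graphs. We use it to describe symmetries: the following graph is vertex-transitive up to a bounded number of edge-slidings.

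Fix $\alpha\in[1/3,2/3]$, and let
\[ Q_t:=2^{\,t-\fl{\alpha t}}\,3^{\fl{\alpha t}} \qquad (t\in\Z). \]
Each ratio $Q_{t+1}/Q_t$ is $2$ or $3$, and for irrational $\alpha$ these ratios form a Sturmian sequence. Let $B^+_\alpha$ be the $4$-regular graph on $\Z[1/6]\times\Z$ obtained by joining each $(x,t)$ to $(x,t+1)$ and to $(x+Q_t,t)$. With $6^t$ in place of $Q_t$, this would be the usual Cayley graph of the Baumslag--Solitar group $BS(1,6)$. Exchanging two consecutive ratios $2,3$ amounts to sliding the edges of one level along the level below. Every shift of our sequence can be undone by three rounds of simultaneous exchanges, and this gives

\begin{proposition} \label{sliding}
For any two vertices $p,q$ of $B^+_\alpha$, there is an isomorphism from $B^+_\alpha$ onto a $9$-iterated edge-sliding twin of $B^+_\alpha$ that maps $p$ to $q$. In particular, $B^+_\alpha$ is roughly transitive.
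\end{proposition}

For irrational $\alpha$, the graph $B^+_\alpha$ already answers Question~\ref{Q Ben}. One further edge-sliding turns it into an $8$-regular graph $\Gamma^+_\alpha$, on which the same maps have additive distortion.

\subsection{Hyperbolic examples, and a dichotomy}

The graph $\Gamma^+_\alpha$ is a tree of lines in which the lines contract as the tree branches. If we let them expand instead, we obtain a second graph $\Gamma^-_\alpha$ of bounded degree. Both are defined in Section~\ref{sec graphs}, and we treat them together.

\begin{theorem} \label{transitive}
For every $\alpha\in[1/3,2/3]$, the graphs $\Gamma^+_\alpha$ and $\Gamma^-_\alpha$ are $(1,14)$-transitive, and for $\Gamma^+_\alpha$ this is witnessed by permutations. Moreover, $\Gamma^+_\alpha$ is amenable and $\Gamma^-_\alpha$ is Gromov-hyperbolic.
\end{theorem}

\begin{theorem} \label{dichotomy}
Fix a sign $\pm$ and $\alpha\in[1/3,2/3]$. The following are equivalent:
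\begin{enumerate}
\item \label{d i} $\Gamma^\pm_\alpha$ is quasi-isometric to a homogeneous metric space;
\item \label{d ii} $\Gamma^\pm_\alpha$ is coarsely equivalent to a metric space whose isometry group is cobounded;
\item \label{d iii} $\alpha$ is rational.
\end{enumerate}
Moreover, for $\beta\in[1/3,2/3]$, the graphs $\Gamma^\pm_\alpha$ and $\Gamma^\pm_\beta$ are quasi-isometric only if $\alpha=\beta$.
\end{theorem}

Theorem~\ref{main} follows by letting $\Gamma=\Gamma^+_\alpha$ with, say, $\alpha=(\sqrt5-1)/2$. Letting $\alpha$ range over the irrationals, we deduce

\begin{corollary}
There are continuum many pairwise non-quasi-isometric $(1,14)$-transitive graphs of bounded degree, none of which is quasi-isometric to a homogeneous metric space. They can be chosen all amenable, or all Gromov-hyperbolic. \qed
\end{corollary}

For rational $\alpha=j/k$ our graphs are familiar up to quasi-isometry. The graph $\Gamma^+_\alpha$ is a model of $BS(1,2^{k-j}3^j)$, and $\Gamma^-_\alpha$ is a model of a millefeuille space of Caprace, Cornulier, Monod \& Tessera \cite{CCMT}. These were classified by Farb \& Mosher \cite{FM} and by Dymarz \cite{Dym}, respectively. Our proof of Theorem~\ref{dichotomy} follows the plan of \cite{FM}: quasi-isometries respect the underlying tree and its height function, and so they act on a boundary that remembers which primes were used. Since the published statements concern periodic trees, we give complete proofs, and indicate the origin of each step where it occurs.

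\subsection{Finite graphs}

Question~\ref{Q Ben} also makes sense for families of finite graphs, if all constants are required to be uniform. Our amenable examples are local limits of finite ones, and so the answer is the same.

\begin{corollary} \label{finite}
There is a sequence of finite, connected, $8$-regular, $(1,14)$-transitive graphs such that, for any $M,A$, only finitely many of its terms are $(M,A)$-quasi-isometric to a homogeneous metric space.
\end{corollary}

\subsection{An application to approximate groups}

A subset $\Lambda$ of a group is an \defi{approximate subgroup} if it is symmetric, contains the identity, and satisfies $\Lambda^2\subseteq\Lambda F$ for a finite set $F$. The large-scale geometry of infinite approximate groups has been developed by Bj\"orklund \& Hartnick \cite{BjH} and by Cordes, Hartnick \& Toni\'c \cite{CHT}. Our examples show that it includes geometries that no group has, not even a locally compact one.

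\begin{corollary} \label{approximate}
Some finitely generated metabelian group has an approximate subgroup which, with the restricted word metric, is not coarsely equivalent to any group with a left-invariant metric.
\end{corollary}

\section{Preliminaries}

\subsection{Distances} \label{sec dist}

We identify a connected graph with its vertex set, endowed with the graph distance $d$. A map $\varphi:X\to Y$ of metric spaces is an \defi{$(M,A)$-quasi-isometry} if
\[ M^{-1}d(p,q)-A\le d(\varphi p,\varphi q)\le M d(p,q)+A \quad\text{for all } p,q\in X, \]
and every point of $Y$ is within distance $A$ of $\varphi(X)$.

We call $\varphi$ a \defi{coarse equivalence} if there are a map $\bar\varphi:Y\to X$, a constant $L$ and a non-decreasing function $\eta$ with the following properties. Both $\varphi$ and $\bar\varphi$ send points at distance $r$ to points at distance at most $\eta(r)$, and both $\bar\varphi\varphi$ and $\varphi\bar\varphi$ move every point by at most $L$. If we can take $\eta(r)=Lr$, we call $\varphi$ an \defi{$L$-equivalence}. Every quasi-isometry is a coarse equivalence. Every coarse equivalence between connected graphs is an $L$-equivalence for some $L$, because it suffices to bound the distance between the images of adjacent vertices.

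A group of isometries is \defi{cobounded} if some bounded neighbourhood of an orbit is the whole space. A graph of bounded degree is \defi{amenable} if it has finite vertex sets in which an arbitrarily small proportion of the vertices have a neighbour outside the set. A graph is \defi{Gromov-hyperbolic} if there is $\delta$ such that any four vertices satisfy
\[ d(p_1,p_2)+d(p_3,p_4)\le\max\{d(p_1,p_3)+d(p_2,p_4),\ d(p_1,p_4)+d(p_2,p_3)\}+\delta. \]

We will use the following standard facts about locally finite trees; see \cite[Chapter III.H]{BH}. An $L$-equivalence $\psi$ between two such trees induces a bijection between their sets of ends. This is compatible with composition, and maps at finite distance induce the same bijection. The image under $\psi$ of the double ray joining two ends is at Hausdorff distance at most $C(L)$ from the double ray joining their images.

\subsection{Edge-sliding} \label{sec ES}

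Following \cite{GM}, two graphs on the same vertex set are \defi{edge-sliding twins} if every edge that lies in just one of them can be written as $pq$ so that, for some vertex $o$, the other graph contains $po$ and both graphs contain $oq$. The common edges form the \defi{frame}. Clearly, the identity between twins is $2$-bi-Lipschitz. Two graphs are \defi{$k$-iterated edge-sliding twins} if they are linked by a sequence of $k$ such steps.

\subsection{The graphs} \label{sec graphs}

Let $R:=\Z[1/6]$, and write $x\mid y$ if $y\in x\Z$. As $1\le3\alpha\le2$, any three consecutive ratios $Q_{t+1}/Q_t$ include both a $2$ and a $3$. Thus
\begin{equation} \label{six}
6Q_t\mid Q_{t+3},
\end{equation}
and in particular $R=\bigcup_t Q_t\Z$. Since $\fl{\alpha(r+t)}-\fl{\alpha r}-\fl{\alpha t}\in\{0,1\}$, we also have
\begin{equation} \label{almost}
\frac{Q_{r+t}}{Q_rQ_t}\in\Big\{1,\frac32\Big\}, \qquad\text{and hence}\qquad Q_{r+t-3}\mid Q_rQ_t\mid Q_{r+t+3}.
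\end{equation}
Finally, with $\kappa_\alpha:=(1-\alpha)\log2+\alpha\log3$ we have
\begin{equation} \label{kappa}
|\log Q_t-\kappa_\alpha t|\le1.
\end{equation}

Let $T=T_\alpha$ be the following tree. Its vertices of \defi{height} $t$ are the cosets $x+Q_t\Z$ with $x\in R$, and two cosets of consecutive heights are adjacent if one contains the other. We write $h(v)$ for the height of $v$. A vertex of height $t$ has one neighbour of height $t-1$, and $Q_{t+1}/Q_t$ neighbours of height $t+1$.

To each vertex $v$ of height $t$ we assign an arithmetic progression $F_v\subset\R$ with difference $P_t$, in one of two ways:
\[ (+)\quad P_t:=Q_t,\ \ F_v:=v; \qquad\qquad (-)\quad P_t:=1/Q_t,\ \ F_v:=P_t\Z. \]
In both cases, for $vw\in E(T)$, one of $F_v,F_w$ consists of every second or every third term of the other. The graph $\Gamma^\pm_\alpha$ has the vertices $(v,x)$ with $v\in V(T)$ and $x\in F_v$. It joins $(v,x)$ to $(w,y)$ by
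\begin{itemize}
\item a \defi{horizontal edge} if $v=w$ and $|x-y|=P_{h(v)}$;
\item a \defi{vertical edge} if $vw\in E(T)$ and $x=y$;
\item a \defi{diagonal edge} if $vw\in E(T)$ and $|x-y|=\min\{P_{h(v)},P_{h(w)}\}$.
\end{itemize}
Let $B^\pm_\alpha$ be the spanning subgraph formed by the horizontal and vertical edges. Each diagonal edge lies in a triangle with a horizontal and a vertical edge, so $B^\pm_\alpha$ and $\Gamma^\pm_\alpha$ are edge-sliding twins. We put $\pi(v,x):=v$ and $\xi(v,x):=x$. We call $\pi^{-1}(v)$ the \defi{fibre} over $v$, and $h(v)$ the height of its vertices.

In case $(+)$, a vertex $(v,x)$ is determined by $x$ and $t=h(v)$, and we denote it by $(x,t)$. This recovers the graph $B^+_\alpha$ of the introduction. The eight neighbours of $(x,t)$ in $\Gamma^+_\alpha$ are
\begin{equation} \label{neighbours}
(x\pm Q_t,t),\qquad (x+iQ_t,t+1),\qquad (x+iQ_{t-1},t-1)\qquad (i\in\{-1,0,1\}).
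\end{equation}

\begin{observation} \label{local}
Let $p=(v,x)$ and $q=(w,y)$ be vertices of $B^\pm_\alpha$.
\begin{enumerate}
\item \label{l i} If $d(p,q)\le r$, then $d(v,w)\le r$ and $|x-y|\le r3^rP_{h(v)}$.
\item \label{l ii} The distance from $q$ to the fibre over $v$ is at most $2d(v,w)$.
\item \label{l iii} If $d(v,w)\le r$ and $|x-y|\le rP_{h(v)}$, then $d(p,q)$ is bounded by a function of $r$.
\end{enumerate}
\end{observation}

Indeed, \ref{l i} and \ref{l ii} are immediate from the definition. For \ref{l iii}, move from $q$ to the fibre over $v$ by \ref{l ii}, and use \ref{l i} to bound the number of horizontal edges still needed.

\section{Proofs of Proposition~\ref{sliding} and Theorem~\ref{transitive}}

For $r\in\Z$ and $x_0\in R$, consider the permutation of $R\times\Z$ given by
\begin{equation} \label{tau}
\tau_{r,x_0}(x,t):=(Q_rx+x_0,\ t+r).
\end{equation}
Any vertex can be mapped to any other by one of these permutations.

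\begin{proof}[Proof of Proposition~\ref{sliding}]
For $\rho\in\R$ let $Q^\rho_t:=2^t(3/2)^{\fl{\alpha t+\rho}}$, and let $B(\rho)$ be the graph on $R\times\Z$ that joins each $(x,t)$ to $(x,t+1)$ and to $(x+Q^\rho_t,t)$. Thus $B(0)=B^+_\alpha$. For $\rho:=\fl{\alpha r}-\alpha r\in(-1,0]$ we have $Q_rQ_t=Q^\rho_{t+r}$, so $\tau_{r,x_0}$ is an isomorphism from $B(0)$ onto $B(\rho)$. It therefore suffices to show that $B(\rho)$ and $B(\rho')$ are $3$-iterated edge-sliding twins whenever $\rho\le\rho'\le\rho+1/3$.

Let $I$ be the set of $t$ with $Q^\rho_t\ne Q^{\rho'}_t$, that is, those $t$ for which $(\alpha t+\rho,\alpha t+\rho']$ contains an integer. Since $\alpha$ is at distance at least $1/3$ from $\Z$, no two elements of $I$ are consecutive. Hence for $t\in I$ the numbers $Q^\rho_t,Q^{\rho'}_t$ are, in some order, twice and three times $Q^\rho_{t-1}=Q^{\rho'}_{t-1}$. It follows that
\[ (x+Q^\rho_t,\,t),\quad (x+Q^\rho_t,\,t-1),\quad (x+Q^{\rho'}_t,\,t-1),\quad (x+Q^{\rho'}_t,\,t) \]
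is a path in both graphs. Take the edge from $(x,t)$ to $(x+Q^\rho_t,t)$, keep its first endvertex fixed, and slide the second along this path. Doing so for all $x\in R$ and $t\in I$ at once turns $B(\rho)$ into $B(\rho')$ in three steps.
\end{proof}

To obtain additive distortion we need a formula for the metric of $\Gamma^\pm_\alpha$. It is a discrete version of a known formula for treebolic spaces \cite{BSSW}. Let $p=(v,x)$ and $q=(w,y)$ have heights $s$ and $t$. Let $a=a(p,q)$ be the least height on the $v$--$w$~path in $T$. For any $\hat v\in v$ and $\hat w\in w$, this is the largest $a\le\min\{s,t\}$ with $Q_a\mid\hat v-\hat w$. Define $b=b(p,q)$ and $D=D(p,q)$ as follows:
\begin{itemize}
\item[$(+)$] $b$ is the least integer $b\ge\max\{s,t\}$ with $|x-y|\le P_b$, and $D:=2(b-a)-|s-t|$;
\item[$(-)$] $b$ is the largest integer $b\le\min\{s,t\}$ with $|x-y|\le P_b$, and $D:=s+t-2\min\{a,b\}$.
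\end{itemize}

\begin{lemma} \label{formula}
Any two vertices $p,q$ of $\Gamma^\pm_\alpha$ satisfy $|d(p,q)-D(p,q)|\le3$.
\end{lemma}

\begin{proof}
We may assume that $s\le t$. For an integer $e\ge0$ put $k(e):=\lceil\log_2(e+2)\rceil$, and note that $e-2k(e)\ge-3$.

\smallskip
\emph{Case $(+)$.} We can write $y-x=\sum_{i=a}^b j_iQ_i$ with $j_i\in\{-1,0,1\}$. Indeed, choose $j_a,\ldots,j_{b-1}$ in turn so that the remainder after step $i$ is a multiple of $Q_{i+1}$. The last remainder is a multiple of $Q_b$ of absolute value less than $2Q_b$. Now descend vertically from $p$ to height $a$, ascend to height $b$ while adding $j_iQ_i$ between heights $i$ and $i+1$, use at most one horizontal edge, and descend vertically to $q$. This shows that $d(p,q)\le D+1$.

Conversely, let $a'$ and $b'$ be the least and the largest height on a $p$--$q$~path, so that $a'\le a$. For each $i$ with $a'\le i<b'$, mark edges of the path between heights $i$ and $i+1$: one if $s\le i<t$, and two otherwise. If $e$ edges remain unmarked, the path has length $2(b'-a')-|s-t|+e$. The marked edges change $\xi$ by at most $2\sum_{i<b'}P_i\le2P_{b'}$ in total, and every other edge changes it by at most $P_{b'}$. Thus $|x-y|\le(e+2)P_{b'}$, which gives $b\le b'+k(e)$. So the length is at least $D+e-2k(e)\ge D-3$.

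\smallskip
\emph{Case $(-)$.} Let $c:=\min\{a,b\}$. Every vertex has a neighbour of smaller height, so we can descend from $p$ and from $q$ to height $c$, changing $\xi$ by less than $P_c$ each time. We arrive at two vertices of the same fibre, at most three horizontal edges apart. Thus $d(p,q)\le D+3$.

Conversely, let $a'\le a$ be the least height on a $p$--$q$~path. Mark two edges between heights $i$ and $i+1$ for $a'\le i<s$, and one for $s\le i<t$. If $e$ edges remain unmarked, the length is $s+t-2a'+e$. As above we have $|x-y|\le(e+2)P_{a'}$, whence $c\ge a'-k(e)$. Again the length is at least $D+e-2k(e)\ge D-3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transitive}]
We start with $\Gamma^+_\alpha$. Let $\tau=\tau_{r,x_0}$. By \eqref{almost}, the number $a(\tau p,\tau q)$ differs from $a(p,q)+r$ by at most $3$, and $b(\tau p,\tau q)$ differs from $b(p,q)+r$ by at most $1$. So $\tau$ changes $D$ by at most $8$, and by Lemma~\ref{formula} it changes $d$ by at most $14$.

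For amenability, take the vertices $(x,t)$ with $x\in\Z$, $0\le x\le nQ_n$ and $0\le t\le n$. By \eqref{neighbours}, such a vertex has a neighbour outside this set only if $t\in\{0,n\}$, or $x$ is within $Q_n$ of $0$ or of $nQ_n$. The proportion of such vertices is $O(1/n)$.

\medskip
We turn to $\Gamma^-_\alpha$. Choose a representative $\hat v$ of each coset $v\in V(T)$. Given $r\in\Z$, $x_0\in R$ and $y_0\in\R$, define $\tau(v,x):=(v',x')$, where
\[ v':=Q_r\hat v+x_0+Q_{h(v)+r}\Z \]
and $x'$ is a point of $F_{v'}$ closest to $P_rx+y_0$. With a suitable choice of $r,x_0,y_0$, this maps any given vertex to any other.

Consider $p,q$ as above. As before, $a(\tau p,\tau q)$ is within $3$ of $a(p,q)+r$. Moreover, $|x'-y'|$ is within $P_{\min\{s,t\}+r}$ of $P_r|x-y|$, and \eqref{almost} gives $P_{r+i}\le P_rP_i\le\frac32P_{r+i}$ for every $i$. Hence $b(\tau p,\tau q)$ is within $2$ of $b(p,q)+r$. So $\tau$ changes $D$ by at most $6$, and $d$ by at most $12$.

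Next, let $q=(w,y)$ be any vertex, of height $t+r$ say. Let $v$ be the coset of height $t$ containing $(\hat w-x_0)/Q_r$, let $x$ be a point of $F_v$ closest to $(y-y_0)/P_r$, and put $p:=(v,x)$. By \eqref{almost} we have $a(\tau p,q)\ge t+r-3$ and $b(\tau p,q)\ge t+r-1$, so $d(\tau p,q)\le9$. Thus $\tau$ is a $(1,14)$-quasi-isometry.

Finally, the function $c:=\min\{a,b\}$ satisfies $c(p,q)\ge\min\{c(p,o),c(o,q)\}-1$ for all $p,q,o$, because both $a$ and $b$ do. Given four vertices, write $c_{ij}:=c(p_i,p_j)$. By symmetry we may assume that $c_{13}$ is the largest of $c_{13},c_{14},c_{23},c_{24}$. Then $c_{12}\ge c_{23}-1$ and $c_{34}\ge c_{14}-1$. Adding these and applying Lemma~\ref{formula} yields
$d(p_1,p_2)+d(p_3,p_4)\le d(p_1,p_4)+d(p_2,p_3)+16$.
\end{proof}

\section{Quasi-isometries preserve fibres and heights} \label{sec rigid}

In this section we fix a sign and an $L$-equivalence $\varphi:B^\pm_\alpha\to B^\pm_\beta$, with $\bar\varphi$ as in Section~\ref{sec dist}. The letter $C$ stands for constants that depend only on $L$, and \defi{near} means within distance $C$. The results are analogues of those of Farb \& Mosher \cite{FM}. Instead of their separation argument we use supports of top-dimensional cycles, in the manner of Bestvina, Kleiner \& Sageev \cite{BKS}.

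\begin{lemma} \label{fibres}
There is a $C$-equivalence $\psi:T_\alpha\to T_\beta$ such that $\pi\varphi(p)$ is near $\psi\pi(p)$ for every vertex $p$.
\end{lemma}

\begin{proof}
View $T$ as a $1$-complex. Then $B^\pm_\alpha$ is the $1$-skeleton of a locally finite cell decomposition of $T\times\R$. For each edge $e$ of $T$, the vertical edges cut the \defi{strip} $e\times\R$ into $2$-cells, each bounded by at most six edges. We use cellular chains with coefficients in $\Z/2$, possibly infinite, and write $V(c)$ for the set of vertices of the cells of a chain $c$. We need two facts, which hold for $\beta$ as well.
\begin{enumerate}[label={\rm(\alph*)}]
\item \label{c a} \emph{Every $2$-cycle $c$ is a union of strips. In particular, $V(c)$ is a union of fibres, and the only finite $2$-cycle is $0$.} This is because each vertical edge lies in exactly two $2$-cells, which are consecutive in a strip.
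\item \label{c b} \emph{A $1$-cycle within distance $r$ of a vertex $p$ bounds a $2$-chain within distance $r'$ of $p$, where $r'$ depends only on $r$.} Indeed, let $p=(v,x)$. By Observation~\ref{local}\ref{l i}, the cycle lies in the product of the ball of radius $r$ around $v$ and the interval of radius $r3^rP_{h(v)}$ around $x$. This product is contractible, so the cycle bounds in the smallest subcomplex containing it. Now apply Observation~\ref{local}\ref{l iii}.
\end{enumerate}

We extend $\varphi$ to chains. For an edge $e$, let $\varphi_\#e$ be a shortest path between the images of its endvertices. For a $2$-cell $\sigma$, let $\varphi_\#\sigma$ be a $2$-chain with boundary $\varphi_\#\partial\sigma$ as in \ref{c b}. The image of a cell lies near the images of its vertices, and $\varphi$ is finite-to-one. Hence $\varphi_\#$ is well defined on infinite chains too, and it commutes with $\partial$. Define $\bar\varphi_\#$ in the same way, and let $\theta:=\bar\varphi_\#\varphi_\#$.

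We claim that $\theta c=c$ for every $2$-cycle $c$. For a vertex $p$, let $H_0p$ be a shortest path from $p$ to $\theta p$. For an edge $e$, the chain $e+\theta e+H_0\partial e$ is a $1$-cycle near $e$, so it bounds a $2$-chain $H_1e$ near $e$. For a $2$-cell $\sigma$, the chain $\sigma+\theta\sigma+H_1\partial\sigma$ is then a finite $2$-cycle, and so it vanishes by \ref{c a}. Summing over the cells of $c$ gives $c+\theta c=H_1\partial c=0$, as claimed.

By construction, every vertex of $V(\varphi_\#c)$ is near $\varphi(V(c))$. By the claim, every vertex of $V(c)$ is near $\bar\varphi(V(\varphi_\#c))$. Applying $\varphi$ to the latter, we see that $\varphi(V(c))$ and $V(\varphi_\#c)$ are at Hausdorff distance at most $C$. For a double ray $\ell$ of $T_\alpha$, the strips over the edges of $\ell$ form a $2$-cycle with vertex set $\pi^{-1}(\ell)$. Using \ref{c a}, we conclude that
\begin{equation} \label{planes}
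\varphi(\pi^{-1}(\ell)) \text{ is at Hausdorff distance at most $C$ from a union of fibres.}
\end{equation}

Now let $p,q$ lie in the same fibre of $B^\pm_\beta$, and put $v:=\pi\bar\varphi(p)$ and $w:=\pi\bar\varphi(q)$. As $T_\alpha$ has minimum degree $3$, it has a double ray $\ell$ through $v$ with $d(w,\ell)=d(w,v)$. The vertex $p$ is near $\varphi(\pi^{-1}(\ell))$. By \eqref{planes} and Observation~\ref{local}\ref{l ii}, so is $q$. Hence $\bar\varphi(q)$ is near $\pi^{-1}(\ell)$, and $d(v,w)=d(w,\ell)\le C$.

Thus $\pi\bar\varphi$ maps each fibre to a set of diameter at most $C$, and by symmetry so does $\pi\varphi$. Let $\psi(v)$ be any vertex of $\pi\varphi(\pi^{-1}(v))$, and define $\bar\psi$ likewise from $\bar\varphi$. Both maps are $C$-Lipschitz, since the fibres over adjacent vertices are joined by an edge. Their compositions are near the identity, since those of $\varphi$ and $\bar\varphi$ are.
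\end{proof}

\begin{lemma} \label{heights}
There is $\gamma\in\R$ such that $|\kappa_\beta h(\psi v)-\kappa_\alpha h(v)-\gamma|\le C$ for every $v\in V(T_\alpha)$.
\end{lemma}

\begin{proof}
For $v\in V(T_\alpha)$ and large $s$, let
\[ f_v(s):=\max\{|\xi\varphi(v,x)| : x\in F_v,\ |x|\le s\}, \qquad \lambda_v:=\limsup_{s\to\infty}f_v(s)/s. \]
Let $vw\in E(T_\alpha)$. Every $(v,x)$ is within distance $2$ of some $(w,y)$. By Observation~\ref{local}\ref{l i} and Lemma~\ref{fibres}, both $|x-y|$ and $|\xi\varphi(v,x)-\xi\varphi(w,y)|$ are bounded independently of $x$. Hence $\lambda_v\le\lambda_w$, and by symmetry $\lambda_v=:\lambda$ does not depend on $v$.

Fix $v$, and let $P$ and $P'$ be the differences of the progressions $F_v$ and $F_{\psi v}$. The values of $\xi\varphi$ at consecutive vertices of the fibre over $v$ differ by at most $CP'$, so $\lambda\le CP'/P$. On the other hand, there are at least $2s/P-1$ vertices $(v,x)$ with $|x|\le s$. The map $\varphi$ is at most $C$-to-one, and it sends these vertices into at most $C$ fibres, each with difference at least $P'/C$. Therefore $2s/P-1\le C(f_v(s)/P'+1)$, and so $\lambda\ge P'/(CP)$.

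We have shown that $0<\lambda<\infty$, and that $|\log P'-\log P-\log\lambda|\le C$ for every $v$. By \eqref{kappa}, the statement holds with $\gamma=\pm\log\lambda$.
\end{proof}

We now pass to the boundary. All descending rays of $T_\alpha$ belong to a single end $\omega$. Let $Z=Z_\alpha$ be the set of the other ends. We identify $z\in Z$ with the double ray from $\omega$ to $z$, which has exactly one vertex of each height. Let $\gp z{z'}$ be the largest height of a common vertex of $z$ and $z'$, with $\gp zz:=\infty$. Note that $\gp z{z''}\ge\min\{\gp z{z'},\gp{z'}{z''}\}$.

\begin{corollary} \label{boundary}
The map $\psi$ induces a bijection $g:Z_\alpha\to Z_\beta$ such that $\psi(v)$ is near $gz$ whenever $v$ lies on $z$, and
\[ |\kappa_\beta\gp{gz}{gz'}-\kappa_\alpha\gp z{z'}-\gamma|\le C \quad\text{for all distinct } z,z'\in Z_\alpha. \]
\end{corollary}

\begin{proof}
The end $\omega$ is the only one along which the height tends to $-\infty$. So by Lemma~\ref{heights}, the bijection between ends induced by $\psi$ maps $\omega$ to $\omega$. This defines $g$, and the first assertion holds by the facts in Section~\ref{sec dist}. The highest common vertex $v$ of $z$ and $z'$ lies on all three double rays between $\omega,z,z'$. Hence $\psi(v)$ is near all three double rays between $\omega,gz,gz'$, and therefore near the highest common vertex of $gz$ and $gz'$. Now apply Lemma~\ref{heights} to $v$.
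\end{proof}

\section{The arithmetic obstruction}

Here we prove Theorem~\ref{dichotomy} and its corollaries. The bulk of the work is in the implication \ref{d ii}$\Rightarrow$\ref{d iii}.

\subsection{Round sets}

A \defi{ball of level $t$} in $Z=Z_\alpha$ is the set of all $z$ passing through a given vertex of height $t$. Giving each such ball the mass $1/Q_t$ defines an additive function $\mu$ on the finite unions of balls.

Let $C\ge0$ and $t$ be integers. A non-empty set $U\subseteq Z$ is \defi{$(C,t)$-round} if it is contained in a ball of level $t-C$ and is a union of balls of level $t+C$. It then consists of at most $3^{2C}$ balls of level $t+C$, and so
\begin{equation} \label{round}
Q_t\,\mu(U) \text{ lies in a finite set of positive rationals that depends only on $C$.}
\end{equation}
We write $\nu_2(m)$ and $\nu_3(m)$ for the exponents of $2$ and $3$ in an integer $m$. The following lemma says that $\alpha$ can be read off any regular hierarchy of round sets. Its proof adapts an argument of Cooper \cite[Appendix]{FM}; see also Falconer \& Marsh \cite{FaM}.

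\begin{lemma} \label{primes}
Let $\cp_0,\cp_1,\ldots$ be partitions of $Z_\alpha$ such that each class of $\cp_n$ is $(C,t_n)$-round, and is the union of exactly $k_n$ classes of $\cp_{n+1}$. Suppose that $t_n\to\infty$ and that $t_{n+1}-t_n$ is bounded. Then $m_n:=k_0\cdots k_{n-1}$ satisfies
\[ \lim_{n\to\infty}\frac{\nu_3(m_n)}{\nu_2(m_n)+\nu_3(m_n)}=\alpha. \]
\end{lemma}

\begin{proof}
Pick $U_0\in\cp_0$, and let $U_{n+1}$ be a class of $\cp_{n+1}$ of largest mass inside $U_n$. Then $r_n:=m_n\mu(U_n)$ is non-decreasing. It is also bounded, because $U_0$ is the union of $m_n$ classes of $\cp_n$, whose masses agree up to a factor of $3^{2C}$. Thus $r_{n+1}/r_n\to1$.

By \eqref{round} and the bound on $t_{n+1}-t_n$, the ratio $\mu(U_{n+1})/\mu(U_n)$ takes only finitely many values. As $r_{n+1}/r_n=k_n\mu(U_{n+1})/\mu(U_n)$, the integers $k_n$ are bounded, and $r_{n+1}/r_n$ too takes only finitely many values. Hence $r_n$ is eventually constant.

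Using \eqref{round} again, the rational number $m_n/Q_{t_n}=r_n/(Q_{t_n}\mu(U_n))$ takes only finitely many values. Therefore $\nu_3(m_n)=\alpha t_n+O(1)$ and $\nu_2(m_n)=(1-\alpha)t_n+O(1)$, and the statement follows.
\end{proof}

The next lemma is where we distinguish a group of quasi-isometries from a mere family of them. It takes the place of the theorem of Mosher, Sageev \& Whyte \cite{MSW} on cobounded quasi-actions on trees; in our situation a short direct argument is available.

\begin{lemma} \label{group}
Let a group $H$ act on $Z_\alpha$. Suppose that there are an integer $C\ge1$, a point $z_0\in Z_\alpha$ and an unbounded function $c:H\to\Z$ such that
\begin{enumerate}[label={\rm(H\arabic*)}]
\item \label{H1} $|\gp{gz}{gz'}-\gp z{z'}-c(g)|\le C$ for all $g\in H$ and all distinct $z,z'\in Z_\alpha$, and
\item \label{H2} for every $z\in Z_\alpha$ there is $g\in H$ with $|c(g)|\le C$ and $\gp{gz_0}z\ge-C$.
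\end{enumerate}
Then $\alpha$ is rational.
\end{lemma}

We postpone its proof to Section~\ref{sec group}, and first deduce the theorem.

\subsection{Proof of Theorem~\ref{dichotomy}}

Recall that $B^\pm_\alpha$ and $\Gamma^\pm_\alpha$ are bi-Lipschitz equivalent, so we may work with either. The implication \ref{d i}$\Rightarrow$\ref{d ii} is trivial.

\medskip
For \ref{d ii}$\Rightarrow$\ref{d iii}, let $f:B^\pm_\alpha\to Y$ be a coarse equivalence, with $\bar f$ as in Section~\ref{sec dist}, and let $H$ be a cobounded group of isometries of $Y$. For $g\in H$ put $\varphi_g:=\bar f\circ g\circ f$. Since $H$ acts by isometries, there is a single constant $L$ with the following properties. Every $\varphi_g$ is an $L$-equivalence. The map $\varphi_g\varphi_{g'}$ is within distance $L$ of $\varphi_{gg'}$, and $\varphi_1$ is within distance $L$ of the identity. Every vertex is within distance $L$ of some $\varphi_g(p_0)$, where $p_0$ is a fixed vertex of height $0$.

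We apply Section~\ref{sec rigid} to each $\varphi_g$, with $\beta=\alpha$. Lemma~\ref{fibres} provides maps $\psi_g$ of $T$ such that $\psi_g\psi_{g'}$ is near $\psi_{gg'}$ and $\psi_1$ is near the identity. Hence the bijections of Corollary~\ref{boundary} define an action of $H$ on $Z$. Moreover, with $v_0:=\pi(p_0)$, every vertex of $T$ is near some $\psi_g(v_0)$. In particular, $c(g):=h(\psi_g v_0)$ is unbounded.

Lemma~\ref{heights}, applied to $v_0$, shows that the number $\gamma$ associated with $\varphi_g$ differs from $\kappa_\alpha c(g)$ by a uniformly bounded amount. So Corollary~\ref{boundary} gives \ref{H1} for all large $C$. To check \ref{H2}, fix $z_0\in Z$ through $v_0$. Given $z\in Z$, let $v$ be its vertex of height $0$, and choose $g$ with $\psi_g(v_0)$ near $v$. For a suitable $C$ we then have $|c(g)|\le C$, and $gz_0$ passes within distance $C$ of $v$. The latter implies that $gz_0$ contains the vertex of $z$ of height $-C$, that is, $\gp{gz_0}z\ge-C$. By Lemma~\ref{group}, $\alpha$ is rational.

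\medskip
For \ref{d iii}$\Rightarrow$\ref{d i}, let $\alpha=j/k$. Consider the graph on $V(T)\times\R$ in which distinct vertices $(v,x),(w,y)$ are adjacent whenever $d(v,w)\le1$ and $|x-y|\le\min\{P_{h(v)},P_{h(w)}\}$. It contains $\Gamma^\pm_\alpha$. Rounding $x$ to a closest point of $F_v$ moves each vertex $(v,x)$ by at most $1$, and defines a Lipschitz map to $\Gamma^\pm_\alpha$ by Observation~\ref{local}\ref{l iii}. So the two graphs are quasi-isometric. For $r\in k\Z$ we have $Q_{r+t}=Q_rQ_t$ for all $t$. Hence $(v,x)\mapsto(Q_rv+x_0,P_rx+y_0)$ is an automorphism of the larger graph for all $x_0\in R$ and $y_0\in\R$. These automorphisms act transitively on the vertices whose height is divisible by $k$. With the restricted metric, these vertices form a homogeneous space quasi-isometric to $\Gamma^\pm_\alpha$.

\medskip
Finally, suppose that $\Gamma^\pm_\beta$ is quasi-isometric to $\Gamma^\pm_\alpha$. Corollary~\ref{boundary}, with the roles of $\alpha$ and $\beta$ exchanged, provides a bijection $Z_\beta\to Z_\alpha$. Let $\cp_n$ consist of the images of the balls of level $n$. These are $(C,t_n)$-round for some $C$, where $t_n:=\fl{(\kappa_\beta n+\gamma)/\kappa_\alpha}$. Thus Lemma~\ref{primes} applies with $m_n=2^{n-\fl{\beta n}}3^{\fl{\beta n}}$, and yields $\beta=\alpha$. \qed

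\subsection{Proof of Lemma~\ref{group}} \label{sec group}

We will construct partitions as in Lemma~\ref{primes} in which $k_n$ is constant. Note that \ref{H1} implies
\begin{equation} \label{quasi}
|c(gg')-c(g)-c(g')|\le3C \qquad\text{and}\qquad |c(g)+c(g^{-1})|\le2C
\end{equation}
for all $g,g'\in H$. As $c$ is unbounded, we can therefore fix $g_0\in H$ with $c(g_0)\ge10C$.

\medskip
\textbf{Step 1}: We find a homomorphism $\chi:H\to\Z$ such that
\begin{equation} \label{positive}
\chi(g)>0 \text{ whenever } c(g)>C.
\end{equation}
It is an instance of the transfer character of a commensurated set, see \cite{Cor}. Let $\co$ be the family of all images of balls under elements of $H$. By \ref{H1}, each member of $\co$ is $(C,t)$-round for some $t$. For $U\in\co$, let $\co(U)$ be the set of members of $\co$ that contain $U$.

We claim that $\co(U)\setminus\co(U')$ is finite for all $U,U'\in\co$. Pick distinct $z,z'\in U$, and a ball containing $U\cup U'$, of level $s$ say. If a $(C,t)$-round set contains $U$, then $t\le\gp z{z'}+C$. If in addition it does not contain $U'$, then $t+C>s$. This leaves finitely many values of $t$, and for each of them only finitely many $(C,t)$-round sets contain $z$. This proves the claim.

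We can thus define
\[ \delta(U,U'):=|\co(U')\setminus\co(U)|-|\co(U)\setminus\co(U')|. \]
This function is $H$-invariant, satisfies $\delta(U,U')+\delta(U',U'')=\delta(U,U'')$, and is positive when $U'\subsetneq U$. The first two properties imply that $\chi(g):=\delta(U,gU)$ is independent of $U$, and that $\chi$ is a homomorphism.

Suppose that $c(g)>C$. Pick $z\in Z$ and an integer $t<\gp z{gz}$, and let $U$ be the ball of level $t$ containing $z$. By \ref{H1}, $gU$ lies in the ball of level $t+1$ containing $gz$, which also contains $z$. Hence $gU\subsetneq U$, and \eqref{positive} follows.

\medskip
\textbf{Step 2}: We define the partitions. Let $N$ be the kernel of $\chi$. For $g\in N$, both $c(g)$ and $c(g^{-1})$ are at most $C$ by \eqref{positive}. Applying \ref{H1} to $g$ and to $g^{-1}$, we obtain
\begin{equation} \label{kernel}
|\gp{gz}{gz'}-\gp z{z'}|\le2C \quad\text{for all } g\in N \text{ and } z\ne z'.
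\end{equation}
Call $z,z'$ equivalent if $\gp{gz}{gz'}\ge0$ for every $g\in N$, and let $\cp_0$ be the resulting partition of $Z$. It is $N$-invariant. Each of its classes lies in a ball of level $0$, and by \eqref{kernel} is a union of balls of level $2C$.

For $n\in\Z$ let $\cp_n:=g_0^n\cp_0$ and $t_n:=c(g_0^n)$. Since $N$ is normal, each $\cp_n$ is $N$-invariant. By \ref{H1}, its classes are $(3C,t_n)$-round. In particular, each class of $\cp_1$ lies in a ball of level $7C$. So $\cp_1$ refines $\cp_0$, and hence $\cp_{n+1}$ refines $\cp_n$ for every $n$. By \eqref{quasi} we have $7C\le t_{n+1}-t_n\le c(g_0)+3C$.

\medskip
\textbf{Step 3}: We show that $N$ acts transitively on the classes of $\cp_0$. If $|c(g)|\le C$, then \eqref{quasi} gives $c(g_0g^{\pm1})\ge4C$, and so $|\chi(g)|<\chi(g_0)$ by \eqref{positive}. Thus all such $g$ lie in finitely many cosets $Ng_1,\ldots,Ng_j$. By \ref{H2} and \eqref{kernel}, every $N$-orbit in $Z$ contains a point $z$ with $\gp{g_iz_0}z\ge-3C$ for some $i\in\{1,\ldots,j\}$. Hence a single ball meets every $N$-orbit.

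As $t_n\to-\infty$ when $n\to-\infty$, this ball lies inside one class of $\cp_n$ for some $n$. Then $N$ is transitive on the classes of $\cp_n$. Conjugating by $g_0^n$, we see that it is transitive on those of $\cp_0$.

\medskip
\textbf{Step 4}: Since $\cp_1$ is $N$-invariant, Step 3 shows that all classes of $\cp_0$ contain the same number $k$ of classes of $\cp_1$. This number is finite, as all these classes are round. Translating by $g_0^n$, each class of $\cp_n$ is the union of exactly $k$ classes of $\cp_{n+1}$. Lemma~\ref{primes} now applies with $m_n=k^n$, and gives
\[ \alpha=\frac{\nu_3(k)}{\nu_2(k)+\nu_3(k)}. \]
So $\alpha$ is rational. \qed

\subsection{Proofs of Corollaries~\ref{finite} and \ref{approximate}}

\begin{proof}[Proof of Corollary~\ref{finite}]
Consider a rational parameter $j/k\in[1/3,2/3]$ with $k\ge3$, and its sequence $(Q_t)$. The integer $m:=Q_k-1$ is coprime to $6$, so there is a ring homomorphism from $R$ onto $\Z/m$. Since $Q_{t+k}=Q_kQ_t$, the image of $Q_t$ depends only on $t$ modulo $k$. Thus \eqref{neighbours} defines an $8$-regular graph $G_{j,k}$ on $\Z/m\times\Z/k$, which is covered by $\Gamma^+_{j/k}$. The distance between two vertices of $G_{j,k}$ is the least distance between two of their lifts. The permutations \eqref{tau} induce permutations of $V(G_{j,k})$, and these therefore change no distance by more than $14$. So $G_{j,k}$ is $(1,14)$-transitive.

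Now let $j_i/k_i$ converge to an irrational $\alpha\in[1/3,2/3]$, and put $G_i:=G_{j_i,k_i}$. Fix $r$. For large $i$ we have $\fl{tj_i/k_i}=\fl{\alpha t}$ whenever $|t|\le r$, so the balls of radius $r$ around $(0,0)$ in $\Gamma^+_{j_i/k_i}$ and in $\Gamma^+_\alpha$ coincide. The covering map is injective on this finite ball for large $i$, because both $k_i$ and the corresponding modulus $m$ tend to infinity. Hence the graphs $G_i$, rooted at $(0,0)$, converge locally to $\Gamma^+_\alpha$.

Suppose that for infinitely many $i$ there is an $(M,A)$-quasi-isometry $f_i$ from $G_i$ to a homogeneous space $Y_i$. Along a non-principal ultrafilter on these indices, let $Y$ be the ultralimit of the spaces $Y_i$ with base points $f_i(0,0)$; see \cite[Chapter I.5]{BH}. The maps $f_i$ induce a quasi-isometry from $\Gamma^+_\alpha$ to $Y$. Given a point $(y_i)$ of $Y$, choose isometries of the $Y_i$ sending the base point to $y_i$. They induce an isometry of $Y$ sending its base point to $(y_i)$. Thus $Y$ is homogeneous, contradicting Theorem~\ref{dichotomy}.
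\end{proof}

\begin{proof}[Proof of Corollary~\ref{approximate}]
Let $G$ be the group of affine maps $u\mapsto2^t(3/2)^ju+x$ with $t,j\in\Z$ and $x\in R$. It is metabelian, and is generated by $u\mapsto u+1$, $u\mapsto2u$ and $u\mapsto3u$. Fix an irrational $\alpha\in[1/3,2/3]$. Let $\Lambda$ consist of the maps with $|j-\alpha t|\le1$, and let $F$ consist of the three maps $u\mapsto(3/2)^iu$ with $|i|\le1$. Then $\Lambda$ is symmetric, contains the identity, and satisfies $\Lambda^2\subseteq\Lambda F$.

To a vertex $p=(x,s)$ of $\Gamma^+_\alpha$ assign the element $g_p:u\mapsto Q_su+x$ of $\Lambda$. The sets $g_pF$ cover $\Lambda$. For $q=(y,t)$ we have
\[ g_p^{-1}g_q:\ u\mapsto\frac{Q_t}{Q_s}\,u+\frac{y-x}{Q_s}. \]
By Lemma~\ref{formula} and \eqref{six}, $d(p,q)$ is bounded on a set of pairs $(p,q)$ if and only if $t-s$ and $(y-x)/Q_s$ take finitely many values on it. This happens if and only if $g_p^{-1}g_q$ has bounded word length. Hence $p\mapsto g_p$ is a coarse equivalence from $\Gamma^+_\alpha$ to $\Lambda$. A group with a left-invariant metric is homogeneous, so the statement follows from Theorem~\ref{dichotomy}.
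\end{proof}

\section{Open problems}

All our infinite examples have exponential growth, and the obstruction lives on the boundary of a tree. Our method therefore says nothing about the following case of Question~\ref{Q Ben}, which is in the spirit of \cite{BFT}.

\begin{question}
Is every roughly transitive graph of polynomial growth quasi-isometric to a homogeneous metric space?
\end{question}

Our proof also depends on three half-planes meeting along each fibre. It would be interesting to know what happens for the quasi-planar graphs of \cite{GM}, that is, the graphs quasi-isometric to a planar graph.

\begin{question}
Is every roughly transitive quasi-planar graph of bounded degree quasi-isometric to a homogeneous metric space?
\end{question}

\end{document}
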